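\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Was}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Pointwise rates in the multivariate CLT]{Regularity of Brenier maps and pointwise rates in the multivariate central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be the quadratic optimal transport map from the standard Gaussian measure on $\R^d$ to the law of a normalized sum of $n$ i.i.d.\ random vectors with a finite exponential moment. We prove that $|T(x)-x|\le C(1+|x|^2)/\sqrt n$ at every point $x$. Thus the quantile inequality of Koml\'os, Major and Tusn\'ady holds in every dimension. The summands may be discrete, and independence may be replaced by a bound on cumulants. Under a third moment alone we prove a pointwise Berry--Esseen bound of order $n^{-1/2}$. We also show that $\sqrt n\,(T(x)-x)$ converges locally uniformly, to a limit given by the Stein equation, exactly when the summands are non-lattice. The proofs rest on a gradient estimate for the Monge--Amp\`ere equation with a singular target. For general targets this estimate shows that $T$ is log-Lipschitz at the Gaussian measure with respect to the $\infty$-Wasserstein distance, and the logarithm is necessary when $d\ge2$.
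\end{abstract}

\maketitle

\noindent{\small{\bf Keywords.} Berry--Esseen bounds; quantile coupling; Brenier map; Stein equation; elliptic regularity.}

\section{Introduction}

\subsection{Quantile coupling and the Stein equation}

Let $W$ be a real random variable with distribution function $F$, and let $Z$ be standard Gaussian, with distribution function $\Phi$. The monotone map $T=F^{-1}\circ\Phi$ gives a coupling $W=T(Z)$ which is optimal for all the Wasserstein distances $\Was_p$, $1\le p\le\infty$. Much of the theory of normal approximation on the line consists of pointwise estimates on this map. If $W$ is a normalized sum of $n$ i.i.d.\ variables with a third moment, the Berry--Esseen theorem gives $T(x)-x=\mathcal O(n^{-1/2})$ locally uniformly. With an exponential moment one has
\begin{equation}\label{eq:kmt}
|T(x)-x|\le C\,\frac{1+x^2}{\sqrt n}.
\end{equation}
This is the quantile inequality of Koml\'os, Major and Tusn\'ady \cite{KMT}, known for coin tossing as Tusn\'ady's lemma. It is the basic step of the Hungarian construction, and it yields the optimal rate in every $\Was_p$, $p<\infty$, by integration. See \cite{MZ} for a survey and \cite{LA} for recent univariate developments.

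Now let $\gamma$ be the standard Gaussian measure on $\R^d$, with density $\omega$, and let $\mu$ be the law of a square-integrable vector $W$. By Brenier's theorem \cite{Br} there is a convex function $\varphi:\R^d\to\R$, unique up to a constant, whose gradient $T=\nabla\varphi$ sends $\gamma$ to $\mu$. This map realizes $\Was_2(\gamma,\mu)$, and maps of this kind serve as multivariate quantile functions in statistics \cite{CGHH,HBCM}. There is no formula for $T$ when $d\ge2$. The function $\varphi$ solves a Monge--Amp\`ere equation, in a weak sense if $\mu$ is singular.

The linearization of this equation is the Stein equation
\begin{equation}\label{eq:stein}
\Delta f-x\cdot\nabla f=h,\qquad \textstyle\int h\,d\gamma=0 .
\end{equation}
Indeed, if $\mu=(1+th)\gamma$, then formally $T(x)=x-t\nabla f_h(x)+\mathcal O(t^2)$, where
\[
f_h(x)=-\int_0^1\E\,h(\sqrt s\,x+\sqrt{1-s}\,Z)\,\frac{ds}{2s},\qquad Z\sim\gamma,
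\]
is Barbour's solution \cite{Ba}. Differentiation under the integral shows that
\begin{equation}\label{eq:factor}
\|\nabla^jf_h\|_\infty\le\|\nabla^jh\|_\infty,\qquad j\ge1 .
\end{equation}
Gallou\"et, Mijoule and Swan \cite{GMS} proved that $\nabla^2f_h$ is Lipschitz up to a logarithm when $h$ is Lipschitz. Using an example of Rai\v c, they showed that this logarithm is unavoidable for $d\ge2$. So even the linearized problem loses a logarithm in the supremum norm, and it is not clear that \eqref{eq:kmt} should survive in higher dimensions.

\subsection{Multivariate rates in transport distances}

The regularity theorem of \cite{GMS} gives the rate $n^{-1/2}\log n$ in $\Was_1$ under a third moment, and Rai\v c \cite{Ra} removed the logarithm. Bonis \cite{Bo} obtained the rate $n^{-1/2}$ in $\Was_p$, $p\ge2$, under a moment of order $p+2$. In particular, for independent centered vectors $Y_i$ whose covariances add up to $I_d$,
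\begin{equation}\label{eq:w2}
\Was_2^2\Big(\sum_iY_i,Z\Big)\le C\sum_i\E|Y_i|^4 ;
\end{equation}
see also \cite{FSWW} and \cite[Theorem 2.1]{Ru}, which treat general covariances. These results bound an average of the displacement. By monotonicity, as in \cite{BJR}, \eqref{eq:w2} only gives the pointwise rate $n^{-1/(d+2)}$ for $T$. General stability theorems for Brenier maps, such as \cite{Be,DM}, are H\"older estimates in $L^2$ and also lose a power of $n$.

Pointwise inequalities in $\R^d$ were obtained by Einmahl \cite{Ei} and Zaitsev \cite{Z96} for a different map, the coordinate-by-coordinate Rosenblatt transform, and for sufficiently smooth laws. Without smoothness, Zaitsev proved exponential bounds of Prokhorov type, in which the coupling depends on the level of the deviation; see \cite{Z02}. On the analytic side, the closest work is that of Goldman, Huesmann and Otto \cite{GHO}. They compare the optimal transport between Lebesgue measure and a nearby rough measure with the solution of a Poisson equation, down to a microscopic scale. To our knowledge, no pointwise bound of optimal order was known for the Brenier map in the central limit theorem when $d\ge2$.

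\subsection{Contribution}

Throughout, $C$ and $c$ denote positive constants depending only on $d$, unless stated otherwise. Where $\varphi$ is not differentiable, our bounds hold for every choice of $T(x)$ in the subdifferential $\partial\varphi(x)$. The main result extends \eqref{eq:kmt} to all dimensions.

\begin{thm}\label{thm:main}
Let $W$ be a random vector in $\R^d$ and $\tau>0$. Assume that on the ball $\{z\in\mathbb C^d:|z|<1/\tau\}$ the Laplace transform of $W$ exists and satisfies
\begin{equation}\label{eq:cum}
\E\,e^{z\cdot W}=\exp\big(\tfrac12\,z\cdot z+\Lambda(z)\big),\qquad \Lambda\text{ holomorphic},\quad|\Lambda(z)|\le\tau|z|^3 .
\end{equation}
Then the Brenier map from $\gamma$ to the law of $W$ satisfies
\[
|T(x)-x|\le C\tau\,(1+|x|^2)\qquad\text{for all }x\in\R^d .
\]
\end{thm}

Up to constants, \eqref{eq:cum} is the isotropic case of Zaitsev's class $\mathcal A_d(\tau)$ \cite{Z02}. A Taylor expansion shows that it holds in each of the following cases, $W$ being centered with covariance $I_d$.
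\begin{itemize}
\item $W$ is a normalized sum of $n$ i.i.d.\ vectors with an exponential moment. Here $\tau=\mathcal O(n^{-1/2})$.
\item $W$ is a sum of independent centered vectors of norm at most $c\tau$.
\item For all unit vectors $v$ and $j\ge3$, the $j$th cumulant of $v\cdot W$ is at most $j!\,(c\tau)^{j-2}$ in absolute value. Such bounds are known for many dependent sums, for instance under a dependency graph \cite{FMN}.
\end{itemize}
In particular, the $\Was_2$-optimal coupling itself satisfies $\E\exp(c|W-Z|/\tau)\le2$, and $\|W-Z\|_{L^p}\le Cp\tau$ for all $p\ge1$.

The second result is the Berry--Esseen theorem for the Brenier map.

\begin{thm}\label{thm:BE}
Let $W=\sum_{i=1}^nX_i$, where the $X_i$ are independent and centered and $W$ has covariance $I_d$. Put $\beta=\sum_i\E|X_i|^3$. Then
\[
|T(x)-x|\le C\beta\,(1+|x|)^{d+4}e^{|x|^2/2}\qquad\text{for all }x\in\R^d .
\]
\end{thm}

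The factor $e^{|x|^2/2}$ is necessary (Remark \ref{rem:opt}). For i.i.d.\ non-lattice summands, Theorem \ref{thm:CF} identifies the limit of $\sqrt n\,(T(x)-x)$. This limit is quadratic in $x$, so the weight in Theorem \ref{thm:main} is optimal too.

The absence of a logarithm in these theorems is a special feature of the central limit theorem. For a general target, the logarithm of \cite{GMS} has a nonlinear counterpart.

\begin{thm}\label{thm:stab}
If $\Was_\infty(\mu,\gamma)\le\eps\le1/2$, then
\[
|T(x)-x|\le C\eps\,\big(\log(1/\eps)+|x|^2\big)\qquad\text{for all }x\in\R^d .
\]
If $d\ge2$, then for every small $\eps$ there is $\mu$ with $\Was_\infty(\mu,\gamma)\le C\eps$ and $|T(0)|=\eps\log(1/\eps)$.
\end{thm}

One step of the proof uses compactness, so the dependence of $C$ on $d$ is not explicit. We do not claim that the polynomial weights in Theorems \ref{thm:BE} and \ref{thm:stab} are optimal.

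\section{Regularity of Brenier maps with singular targets}\label{sec:reg}

We write $\jb x=1+|x|$, $B(x,r)$ for the open ball, and $A^\eps$ for the open $\eps$-neighbourhood of a set $A$. The norms $\|\cdot\|_1$ refer to Lebesgue measure. We fix a radial probability density $\eta\in C_c^\infty(B(0,1))$ and put $\eta_s=s^{-d}\eta(\cdot/s)$. Given $\mu$ and its potential $\varphi$, let
\[
u(x)=\varphi(x)-\tfrac12|x|^2,\qquad D(x)=\max\{|y-x|:\ y\in\partial\varphi(x)\}.
\]
The function $D$ is locally bounded and upper semicontinuous.

Three elementary facts are used repeatedly. First, $\omega$ is comparable to $\omega(x_0)$ on $B(x_0,2/\jb{x_0})$. Second, if $\zeta$ is supported in a ball of radius $r$ and $i\le j$, then $\|\nabla^i\zeta\|_p\le Cr^{j-i}\|\nabla^j\zeta\|_p$ for $p=1,\infty$. Third, by the embedding $W^{d,1}\subset L^\infty$ on a cube,
\begin{equation}\label{eq:sob}
\sum_Q\eps^d\sup_Q|g|\le C\sum_{j=0}^d\eps^j\|\nabla^jg\|_1,
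\end{equation}
where $Q$ runs over the cubes of a grid of mesh $\eps$.

The first estimate converts weak information into a pointwise bound.

\begin{prop}\label{prop:grad}
Let $x_0\in\R^d$, $0<r\le1/\jb{x_0}$ and $\eps>0$. Assume that for all $\zeta\in C_c^\infty(B(x_0,r))$,
\begin{equation}\label{H1}
\Big|\int\zeta\,\nabla u\,dx\Big|\le\eps\,r^{d+4}\|\nabla^4\zeta\|_\infty .
\end{equation}
If $\eps<r$, assume also that for all such $\zeta$,
\begin{equation}\label{H2}
\Big|\int\zeta\,d(\mu-\gamma)\Big|\le\omega(x_0)\Big(\frac\eps r\|\zeta\|_1+\frac{\eps\,\|\nabla\zeta\|_1}{\log(er/\eps)}+\sum_{j=2}^{d+2}\eps^j\|\nabla^j\zeta\|_1\Big).
\end{equation}
Then $D(x_0)\le C\eps$.
\end{prop}

Here is the idea; the proof is in Section \ref{sec:proofs}. Suppose the displacement reaches a size $M\gg\eps$. At scales $s\gg M$ the equation can be linearized with an error $M^2/s$, and these errors are summable over dyadic scales. Hence the average of $\nabla u$ at scale $LM$ is $\mathcal O(M/L)$. At scales comparable to $M$, on the other hand, $T$ almost preserves Lebesgue measure. A Liouville theorem then forces it to be close to a translation of length $M$, which is a contradiction.

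Far from the origin, \eqref{H1} will come from a concentration inequality for the potential.

\begin{prop}\label{prop:pot}
Let $\psi\in C^2(\R^d)$ satisfy $\frac12I_d\le\nabla^2\psi\le2I_d$, and let $\nu$ be the image of $\mu$ under $(\nabla\psi)^{-1}$. Let $f=\varphi-\psi$ and let $m$ be a median of $f$ under $\gamma$. Assume that $0<\eps\le S$ and that, for all Borel sets $A$ and $|s|\le S$,
\begin{equation}\label{eq:sets}
\nu(A)\ge\Phi(s)\quad\Longrightarrow\quad\gamma(A^\eps)\ge\Phi(s-\eps).
\end{equation}
Then $\gamma(|f-m|>27\eps S)\le2\Phi(-S)$.
\end{prop}

\begin{proof}
Let $y=\nabla\varphi(x)$ and $z=(\nabla\psi)^{-1}(y)$. The function $x'\mapsto\psi(x')-y\cdot x'$ is minimal at $z$, and its Hessian is at most $2I_d$. By convexity of $\varphi$, for every $x'$,
\[
f(x')\ge f(x)+[\psi(x)-y\cdot x]-[\psi(x')-y\cdot x']\ge f(x)-|x'-z|^2 .
\]
Hence the closed set $A=\{z:\ f(x')+|x'-z|^2\ge t\text{ for all }x'\}$ satisfies $\nu(A)\ge\gamma(f\ge t)$. Moreover $f\ge t-9\eps^2$ on $A^{3\eps}$. The Gaussian isoperimetric inequality says that $\gamma(F)\ge\Phi(a)$ implies $\gamma(F^b)\ge\Phi(a+b)$. Together with \eqref{eq:sets}, it gives for $|s|\le S$
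\[
\gamma(f\ge t)\ge\Phi(s)\quad\Longrightarrow\quad\gamma(f\ge t-9\eps^2)\ge\Phi(s+\eps).
\]
Choose $t_0$ with $\gamma(f>t_0)\le\Phi(-S)\le\gamma(f\ge t_0)$, and apply this implication $\lceil2S/\eps\rceil\le3S/\eps$ times. We get $\gamma(f<t_0-27\eps S)\le\Phi(-S)$. The interval $[t_0-27\eps S,t_0]$ therefore contains $m$, and the claim follows.
\end{proof}

\begin{lem}\label{lem:mean}
Let $R=\jb{x_0}$, and let $a$ be a positive increasing function with $a(2S)\le16a(S)$. Assume that $\gamma\big(\{|f-m|>a(S)\}\cap B(x_0,R)\big)\le2\Phi(-S)$ for all $S\ge1$. Then
\[
r^{-d}\int_{B(x_0,r)}|f-m|\,dx\le Ca(R)\qquad\text{for }1/R\le r\le R .
\]
\end{lem}

\begin{proof}
We have $\omega\ge ce^{-2R^2}$ on $B(x_0,R)$. For $S\ge4R$, the proportion of $B(x_0,r)$ on which $|f-m|>a(S)$ is thus at most $CR^de^{2R^2-S^2/2}\le Ce^{-S^2/4}$. Sum over $S=2^jR$, $j\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
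Fix $x_0$ and put $R=\jb{x_0}$, $r=1/R$, $\eps'=C_1\eps(R^2+\log(1/\eps))$, with $C_1$ large. Since $\mu(A)\le\gamma(A^{2\eps})$ for all $A$, Proposition \ref{prop:pot} applies with $\psi=|x|^2/2$, with $2\eps$, and with any $S\ge1$. By Lemma \ref{lem:mean}, the mean of $|u-m|$ on $B(x_0,r)$ is at most $C\eps R$. An integration by parts gives \eqref{H1} with $\eps'$. If $\eps'<r$, a coupling which moves points by at most $\eps$ gives, with \eqref{eq:sob},
\[
\Big|\int\zeta\,d(\mu-\gamma)\Big|\le\eps\int\sup_{B(x,\eps)}|\nabla\zeta|\,d\gamma(x)\le C\omega(x_0)\sum_{j=1}^{d+1}\eps^j\|\nabla^j\zeta\|_1 .
\]
This implies \eqref{H2} with $\eps'$, because $\log(er/\eps')\le\log(e/\eps)$. Hence $D(x_0)\le C\eps'$.

For the example, take $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$, and let
\[
g=\eps\chi\log(|x|^2+\eps),\qquad u=x_1g,\qquad v=\omega^{-1}\big(\partial_2(\omega x_2g),-\partial_1(\omega x_2g),0,\dots,0\big).
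\]
We have $|x|^2|g|\le C\eps$, and $|\nabla^jg|\le C\eps(|x|+\sqrt\eps)^{-j}$ for $j=1,2$. It follows that
\[
|\nabla u-v|\le C\eps,\qquad|v|\le C\eps\log(1/\eps),\qquad|\nabla^2u|+|\nabla v|\le C\sqrt\eps .
\]
For small $\eps$, the map $T(x)=x+\nabla u(x)$ is the gradient of a convex function. It is therefore the Brenier map onto its image $\mu$, and $|T(0)|=\eps\log(1/\eps)$. Since $\operatorname{div}(\omega v)=0$, the time-one flow $\Psi$ of $v$ preserves $\gamma$. Also $|\Psi(x)-x-v(x)|\le\|v\|_\infty\|\nabla v\|_\infty\le C\eps$. The coupling $(\Psi(Z),T(Z))$ shows that $\Was_\infty(\mu,\gamma)\le C\eps$.
\end{proof}

\section{Pointwise rates in the multivariate central limit theorem}

The logarithm in Theorem \ref{thm:stab} comes from the term $\|\nabla\zeta\|_1$ in \eqref{H2}. The next lemma shows that this term is absent when the characteristic function $\hat\mu$ is close to the Gaussian one up to frequency $1/\eps$.

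\begin{lem}\label{lem:fourier}
Let $\mu$ be a probability measure with $\int_{|\xi|\le1/\eps}|\hat\mu(\xi)-e^{-|\xi|^2/2}|\,d\xi\le\kappa\le1$. Then for all $\zeta\in C_c^\infty(\R^d)$,
\[
\Big|\int\zeta\,d(\mu-\gamma)\Big|\le C\Big(\kappa\|\zeta\|_1+\sum_{j=2}^{d+2}\eps^j\|\nabla^j\zeta\|_1\Big).
\]
\end{lem}

\begin{proof}
Let $k$ be an even probability density in the Schwartz class, with $k(0)>0$ and $\hat k$ supported in the unit ball. Put $k_\eps=\eps^{-d}k(\cdot/\eps)$. By Fourier inversion, the densities of $\mu*k_\eps$ and $\gamma*k_\eps$ are bounded by $C$ and differ by at most $C\kappa$. Hence $|\int\zeta*k_\eps\,d(\mu-\gamma)|\le C\kappa\|\zeta\|_1$, and both $\mu$ and $\gamma$ give mass at most $C\eps^d$ to any cube of side $\eps$. As $k$ is even, $g=\zeta-\zeta*k_\eps$ satisfies $\|\nabla^jg\|_1\le C\eps^2\|\nabla^{j+2}\zeta\|_1$. Now bound $\int|g|\,d(\mu+\gamma)$ by \eqref{eq:sob}.
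\end{proof}

\subsection{Proof of Theorem \ref{thm:BE}}

We first note that
\begin{equation}\label{eq:trunc}
\Was_2^2(\mu,\gamma)\le C\beta',\qquad\beta':=\sum_i\E\min(|X_i|^2,|X_i|^4)\le\beta .
\end{equation}
This is trivial if $\beta'>1/4$. Otherwise let $W'$ be the sum of the vectors $X_i\mathbf 1_{|X_i|\le1}$, recentered, and let $\Sigma$ be its covariance. Then $\E|W-W'|^2\le\beta'$, whence $\|\Sigma^{1/2}-I_d\|_{op}\le\sqrt{\beta'}$. Applying \eqref{eq:w2} to $\Sigma^{-1/2}W'$ gives \eqref{eq:trunc}.

Next we use the Stein equation to check \eqref{H1}. For $\zeta\in C_c^\infty(\R^d)$ and $1\le i\le d$, the function $h=-\partial_i\zeta/\omega$ has Gaussian mean zero. Since $\int|\nabla u|^2d\gamma=\Was_2^2(\mu,\gamma)<\infty$, we may integrate by parts in \eqref{eq:stein} to get
\[
\int\zeta\,\partial_iu\,dx=\int uh\,d\gamma=-\int\nabla f_h\cdot\nabla u\,d\gamma .
\]
Taylor's formula for $f_h(x+\nabla u(x))$ then yields
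\begin{equation}\label{eq:lin}
\Big|\int\zeta\,\partial_iu\,dx+\int f_h\,d(\mu-\gamma)\Big|\le C\|\nabla^2f_h\|_\infty\,\beta' .
\end{equation}
Lindeberg's replacement argument gives $|\int f_h\,d(\mu-\gamma)|\le C\beta\|\nabla^3f_h\|_\infty$.

Fix $x_0$ and put $R=\jb{x_0}$, $r=1/R$. If $\zeta$ is supported in $B(x_0,r)$, the derivatives of $h$ of order at most three are bounded by $C\|\nabla^4\zeta\|_\infty/\omega(x_0)$. By \eqref{eq:factor} and \eqref{eq:lin}, condition \eqref{H1} holds with
\[
\eps=C_1\beta R^{d+4}/\omega(x_0)
\]
for $C_1$ large. If $\eps<r$, then $\beta\le1/C_1$. The classical bound \cite[Chapter V, Lemma 1]{Pe}, applied to the projections of $W$, reads
\begin{equation}\label{eq:petrov}
|\hat\mu(\xi)-e^{-|\xi|^2/2}|\le16\beta|\xi|^3e^{-|\xi|^2/3}\qquad\text{for }|\xi|\le1/(4\beta).
\end{equation}
So Lemma \ref{lem:fourier} applies at scale $4\beta$ with $\kappa=C\beta$, and it gives \eqref{H2}. Proposition \ref{prop:grad} concludes the proof. \qed

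\begin{remark}\label{rem:opt}
Let $d=1$ and fix a large $x$. Let $X_1$ equal $\pm x$ with probability $p/2$ each, and $0$ otherwise. Take the other summands Gaussian, and so small that $\beta\le2px^3$. For small $p$ we have $\Prob(W>x)-\Prob(Z>x)\ge p/5$, and hence $T(x)-x\ge c\beta x^{-3}e^{x^2/2}$. Adding independent Gaussian coordinates gives the same example in $\R^d$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

Let $K(h)=\log\E e^{h\cdot W}$, let $J$ be its Legendre transform, and let $P$ be the cubic term in the Taylor series of $\Lambda$. Cauchy's estimates give $|\nabla^j\Lambda(z)|\le C\tau|z|^{3-j}$ for $j\le3$, and $|\Lambda(z)-P(z)|\le C\tau^2|z|^4$, when $|z|\le1/(2\tau)$. Inverting $\nabla K$, we find for $\tau|y|\le c$ that
\begin{equation}\label{eq:J}
J(y)=\tfrac12|y|^2-P(y)+\mathcal O(\tau^2|y|^4),\qquad|\nabla J(y)|\le2|y|,\qquad\nabla^2J(y)=I_d+\mathcal O(\tau|y|).
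\end{equation}
Put $q=(2\pi)^{-d/2}e^{-J}$. The following substitute for a local limit theorem is proved in Section \ref{sec:proofs}.

\begin{lem}\label{lem:llt}
Under \eqref{eq:cum}, there is $c_1>0$, depending only on $d$, with the following properties.

\emph{(a)} If $R=\jb{y_0}\le c_1/\tau$ and $\zeta\in C_c^\infty(B(y_0,1/R))$, then
\[
\Big|\int\zeta\,d\mu-\int\zeta q\,dy\Big|\le Cq(y_0)\Big(\tau R\|\zeta\|_1+\sum_{j=2}^{d+2}\tau^j\|\nabla^j\zeta\|_1\Big).
\]

\emph{(b)} There is $\ell\le C\tau$ such that, for every Borel set $F\subset\{\jb y\le c_1/\tau\}$,
\[
\mu(F)\le\int_{F^{4\ell}}e^{C\tau\jb y}q\,dy,\qquad\mu(F^{4\ell})\ge\int_Fe^{-C\tau\jb y}q\,dy .
\]
\end{lem}

\emph{Step 1: points far from the origin.} We combine concentration with monotonicity, as Colombo and Fathi do in \cite{CF}. Chernoff's bound and \eqref{eq:cum} give
\begin{equation}\label{eq:tail}
\Prob(|W|\ge t)\le C\exp\big(-c\min(t^2,t/\tau)\big).
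\end{equation}
Let $0\ne y\in\partial\varphi(x)$. For almost every $z\in B(x+2y/|y|,1)$ we have $\nabla\varphi(z)\cdot(z-x)\ge y\cdot(z-x)\ge|y|$, so $|\nabla\varphi(z)|\ge|y|/3$. This ball has Gaussian measure at least $e^{-C\jb x^2}$. By \eqref{eq:tail},
\begin{equation}\label{eq:growth}
|y|\le C(\jb x+\tau\jb x^2).
\end{equation}
This proves the theorem wherever $\tau\jb x$ exceeds a fixed constant. From now on we fix $x_0$, put $R=\jb{x_0}$, and assume that $\tau R$, hence also $\tau$, is smaller than a suitable constant.

\emph{Step 2: comparison with an approximate solution.} Let $\chi\in C_c^\infty(B(0,3))$ equal $1$ on $B(0,2)$. For a small constant $c_2$, set
\[
\psi(x)=\tfrac12|x|^2+\tfrac13\chi(\tau x/c_2)P(x),\qquad\mathcal B=B(0,c_2/\tau).
\]
Then $\frac12I_d\le\nabla^2\psi\le2I_d$. Define $\nu,f,m$ as in Proposition \ref{prop:pot}. Since $x\cdot\nabla P=3P$, \eqref{eq:J} gives $J(\nabla\psi(x))=\frac12|x|^2+\mathcal O(\tau^2|x|^4)$ on $2\mathcal B$. On the same ball, $\log\det\nabla^2\psi(x)=\mathcal O(\tau|x|)$. Apply Lemma \ref{lem:llt}(b) to $F=\nabla\psi(A\cap\mathcal B)$ and change variables. For every Borel set $A$ we get
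\begin{equation}\label{eq:pull}
\nu(A)\le\nu(\mathcal B^c)+\int_{A^{8\ell}\cap2\mathcal B}e^{w}d\gamma,\qquad\nu(A^{8\ell})\ge\int_{A\cap\mathcal B}e^{-w}d\gamma,
\end{equation}
where $w(x)=C(\tau\jb x+\tau^2|x|^4)$. This constant $C$ does not depend on $c_2$, so we may assume that $w\le1+|x|^2/4$ on $2\mathcal B$.

Let $|s|\le c_3/\tau$, with $c_3$ small. By \eqref{eq:tail},
\[
\nu(\mathcal B^c)+\gamma(\mathcal B^c)\le Ce^{-c/\tau^2}\le C\tau\Phi(-|s|).
\]
On $2\mathcal B$ we have $|e^{\pm w}-1|\le C\tau\jb x^4e^{|x|^2/4}$. The $\gamma$-integral of this bound over $\{|x|>4\jb s\}$ is also at most $C\tau\Phi(-|s|)$. On $\{|x|\le4\jb s\}$ we have $w\le\lambda:=C(\tau\jb s+\tau^2\jb s^4)$. Thus \eqref{eq:pull} implies
\begin{equation}\label{eq:two}
\nu(A)\le e^\lambda\gamma(A^{8\ell})+C\tau\Phi(-|s|),\qquad e^{-\lambda}\gamma(A)\le\nu(A^{8\ell})+C\tau\Phi(-|s|).
\end{equation}

Suppose that $\nu(A)\ge\Phi(s)$. If $s\le0$, the first inequality gives $\gamma(A^{8\ell})\ge e^{-\lambda}(1-C\tau)\Phi(s)$. If $s>0$, apply the second one to the complement of $A^{8\ell}$, whose $8\ell$-neighbourhood does not meet $A$. This gives $1-\gamma(A^{8\ell})\le e^\lambda(1+C\tau)\Phi(-s)$. The derivative of $\log\Phi$ is at least $c\jb s$ on $(-\infty,-|s|+\jb s/2]$. In both cases we conclude that
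\[
\gamma(A^{8\ell})\ge\Phi(s-\eps_s),\qquad\eps_s=C(\tau+\tau^2\jb s^3),
\]
where $8\ell\le\eps_s\le\jb s/2$ if $c_3$ and $\tau$ are small. So \eqref{eq:sets} holds with $\eps=\eps_S$ whenever $1\le S\le c_3/\tau$.

\emph{Step 3: the size of the potential.} By Proposition \ref{prop:pot}, for $1\le S\le c_3/\tau$,
\[
\gamma(|f-m|>a(S))\le2\Phi(-S),\qquad a(S)=C(\tau S+\tau^2S^4).
\]
By \eqref{eq:growth}, $f$ is $C/\tau$-Lipschitz on $\mathcal B$. It takes the value $m$ there, because $\gamma(\mathcal B)>1/2$. Hence $|f-m|\le C\tau^{-2}$ on $\mathcal B\supset B(x_0,R)$. After enlarging the constant in $a$, the hypothesis of Lemma \ref{lem:mean} therefore holds for $S>c_3/\tau$ as well. We obtain
\begin{equation}\label{eq:meanf}
r^{-d}\int_{B(x_0,r)}|f-m|\,dx\le C(\tau R+\tau^2R^4),\qquad1/R\le r\le R .
\end{equation}
On $B(x_0,R)$ we have $u=f+P/3$ and $|\nabla P|\le C\tau R^2$.

\emph{Step 4: the case $\tau R^3\ge1$.} Take $r=\tau R^2\in[1/R,R]$. The function $f-m+|x-x_0|^2$ is convex, and by \eqref{eq:meanf} the mean of its absolute value on $B(x_0,r)$ is at most $Cr^2$. The subgradients of a convex function at the center of a ball of radius $r$ are bounded by $C/r$ times this mean \cite[\S6.3]{EG}. Hence $D(x_0)\le C\tau R^2$.

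\emph{Step 5: the case $\tau R^3<1$.} Take $r=1/R$ and $\eps=C_1\tau R^2$, with $C_1$ large. The right side of \eqref{eq:meanf} is now at most $C\tau R$. For $\zeta\in C_c^\infty(B(x_0,r))$ it follows that
\[
\Big|\int\zeta\,\nabla u\,dx\Big|\le Cr^d\big(\tau R\|\nabla\zeta\|_\infty+\tau R^2\|\zeta\|_\infty\big),
\]
which gives \eqref{H1}. By \eqref{eq:J}, $|q-\omega|\le C\tau R^3\omega(x_0)$ on $B(x_0,r)$. Since $\eps/r=C_1\tau R^3$, Lemma \ref{lem:llt}(a) gives \eqref{H2}. Proposition \ref{prop:grad} yields $D(x_0)\le C\tau R^2$. \qed

\section{Extension to a first order expansion}

Let $X$ be centered, with covariance $I_d$ and $\E|X|^3<\infty$. Let $\mu_n$ be the law of the normalized sum of $n$ independent copies of $X$, with Brenier map $T_n(x)=x+\nabla u_n(x)$. The first Edgeworth polynomial is
\[
H(x)=\tfrac16\E\big[(X\cdot x)^3-3|X|^2X\cdot x\big],
\]
and the corresponding solution of \eqref{eq:stein} is $f_H=-H/3$. The following is a multivariate Cornish--Fisher expansion.

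\begin{thm}\label{thm:CF}
The convergence
\[
\sqrt n\,\big(T_n(x)-x\big)\longrightarrow-\nabla f_H(x)=\tfrac16\E\big[\big((X\cdot x)^2-|X|^2\big)X\big]
\]
holds uniformly on compact sets if and only if $|\E e^{i\xi\cdot X}|<1$ for all $\xi\ne0$.
\end{thm}

\begin{proof}
Put $U_n=\sqrt n\,(u_n-u_n(0))$ and $U=H/3$. Lindeberg's argument, with the Taylor expansion carried to order three, shows that for $g$ with bounded third and fourth derivatives
\[
\sqrt n\int g\,d(\mu_n-\gamma)\to\tfrac16\E\,\nabla^3g(Z)[X,X,X]=\int gH\,d\gamma ,
\]
where $Z$ is independent of $X$. In \eqref{eq:trunc}, $\beta'=o(n^{-1/2})$ by dominated convergence. So \eqref{eq:lin} gives
\[
\int\zeta\,\partial_iU_n\,dx\to-\int f_hH\,d\gamma=-\int hf_H\,d\gamma=\int\zeta\,\partial_iU\,dx .
\]
By Theorem \ref{thm:BE}, the $U_n$ are locally Lipschitz, uniformly in $n$. Hence $U_n\to U$ locally uniformly.

Assume the non-lattice condition. Fix a compact set and a small $r>0$. Below, $C$ may depend on this set and on the law of $X$, but not on $r$. For $x_0$ in the set, let $b=\nabla U(x_0)/\sqrt n$. We apply Proposition \ref{prop:grad} to $T_n-b$, which is the Brenier map onto a translate $\mu_n'$ of $\mu_n$. For large $n$,
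\[
|U_n(x)-U(x_0)-\nabla U(x_0)\cdot(x-x_0)|\le Cr^2\qquad\text{on }B(x_0,r).
\]
This gives \eqref{H1} with $\eps=Cr/\sqrt n$. Outside the range of \eqref{eq:petrov}, $\hat\mu_n(\xi)$ is exponentially small in $n$ for $|\xi|\le\sqrt n/r$. So for large $n$, Lemma \ref{lem:fourier} applies to $\mu_n'$ at scale $r/\sqrt n$ with $\kappa=C/\sqrt n$, and \eqref{H2} follows. Thus $|\sqrt n\,(T_n(x_0)-x_0)-\nabla U(x_0)|\le Cr$ for large $n$, uniformly in $x_0$. Let $r\to0$.

Conversely, suppose $|\E e^{i\xi\cdot X}|=1$ for some $\xi\ne0$. Then $\sqrt n\,\xi\cdot T_n$ lies almost everywhere in a translate of $2\pi\mathbb Z$. Uniform convergence would keep the continuous function $\sqrt n\,\xi\cdot x+\xi\cdot\nabla U(x)$ within $o(1)$ of that translate on the unit ball. This is impossible, since its oscillation tends to infinity.
\end{proof}

\section{The deferred proofs}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:grad}]
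Change variables by $x\mapsto(x-x_0)/r$ in both source and target, and rename $\eps/r$ as $\eps$. We may then assume that the ball is $B(0,1)$ and that $\gamma$ is replaced by $\rho\,dx$, where $\rho(x)=\exp(-b\cdot x-a|x|^2/2)$ with $|b|\le1$ and $0<a\le1$. Condition \eqref{H1} holds with $r=1$, and \eqref{H2} becomes
\begin{equation}\label{H2b}
\Big|\int\big(\zeta(\nabla\varphi)-\zeta\big)\rho\,dx\Big|\le\eps\|\zeta\|_1+\frac{\eps\|\nabla\zeta\|_1}{\log(e/\eps)}+\sum_{j=2}^{d+2}\eps^j\|\nabla^j\zeta\|_1 .
\end{equation}
We must show that $D(0)\le C\eps$. Put $N=d+4$.

\emph{Step 1: a rough bound.} Let $|x|\le1/2$, $s\le1/6$, and $x+v\in\partial\varphi(x)$ with $v\ne0$. By monotonicity, for almost every $z$,
\[
v\cdot(z-x)\le\nabla u(z)\cdot(z-x)+|z-x|^2 .
\]
Integrate this against $\eta_s(z-x-2sv/|v|)$ and use \eqref{H1}. We get $2s|v|\le C\eps s^{1-N}+9s^2$, that is, $D(x)\le C(\eps s^{-N}+s)$. This settles the case $\eps\ge1$. For $\eps<1$, the choice $s=\eps^{1/(N+1)}/6$ gives
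\begin{equation}\label{eq:rough}
D(x)^{N+1}\le C\eps\qquad\text{for }|x|\le1/2 .
\end{equation}

\emph{Step 2: choice of a point.} Suppose that the proposition fails. Then $D(0)/\eps\to\infty$ along a sequence of examples with $\eps<1$. We omit the index, and all limits refer to this sequence. Let $x_*$ maximize $(\frac12-|x|)^ND(x)$ over $|x|\le1/2$, and put $\delta=\frac12-|x_*|$ and $M=D(x_*)$. Then $M\delta^N\ge2^{-N}D(0)$. Together with \eqref{eq:rough}, this shows that
\begin{equation}\label{eq:limits}
\frac{\eps}{M\delta^N}\to0,\qquad\frac\eps M\to0,\qquad\frac M\delta\to0 .
\end{equation}
By maximality, $D\le2^NM$ on the closed ball of center $x_*$ and radius $\delta/2$. We also have a confinement property: if $2^NM\le s\le\delta/6$, then
\begin{equation}\label{eq:conf}
|z-x_*|\ge3s\quad\Longrightarrow\quad|z+t\nabla u(z)-x_*|\ge2s\quad\text{for all }t\in[0,1].
\end{equation}
Indeed, $z+t\nabla u(z)-x_*$ is the gradient of a convex function. Its radial component is thus nondecreasing along each ray from $x_*$, and at distance $3s$ it is at least $3s-2^NM$.

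\emph{Step 3: the scale $M$.} The convex functions
\[
\varphi_*(z)=\tfrac12|z|^2+M^{-2}\big(u(x_*+Mz)-u(x_*)\big)
\]
satisfy $|\nabla\varphi_*(z)-z|\le2^N$ on balls which exhaust $\R^d$. Along a subsequence they converge locally uniformly to a convex function $\varphi_\infty$ with the same bound, and their gradients converge almost everywhere. For $\zeta\in C_c^\infty(\R^d)$, apply \eqref{H2b} to $\zeta((\cdot-x_*)/M)$ and divide by $M^d\rho(x_*)$. The right side tends to $0$ by \eqref{eq:limits}. By \eqref{eq:conf}, the rescaled integral on the left extends over a fixed ball. Hence $\int\zeta(\nabla\varphi_\infty)=\int\zeta$, so $\nabla\varphi_\infty$ preserves Lebesgue measure.

The vectors which are subgradients of $\varphi_\infty$ at two different points form a null set, so the preimage of this set is null. For a compact set $E$, the preimage of $\partial\varphi_\infty(E)$ under $\nabla\varphi_\infty$ therefore differs from $E$ by a null set, and $|\partial\varphi_\infty(E)|=|E|$. In other words, $\det\nabla^2\varphi_\infty=1$ on $\R^d$ in the sense of Alexandrov. The theorem of J\"orgens, Calabi and Pogorelov states that every such entire convex solution is a quadratic polynomial; see \cite{CL,Fi}. Since $\nabla\varphi_\infty(z)-z$ is bounded, it is a constant vector. This vector has length $1$, because subgradients of $\varphi_*$ at $0$ converge to $\nabla\varphi_\infty(0)$ and $D(x_*)=M$. Setting $A_s=\int\eta_s(z-x_*)\nabla u(z)\,dz$, we conclude that
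\begin{equation}\label{eq:small}
|A_{LM}|/M\to1\qquad\text{for every fixed }L>0 .
\end{equation}

\emph{Step 4: the larger scales.} The function $\eta_1-\eta_2$ is radial with integral zero, so it equals $\Delta\theta$ for a radial $\theta\in C_c^\infty(B(0,2))$. Let $2^NM\le s\le\delta/6$, and put
\[
g(z)=s^{1-d}(\partial_i\theta)\big((z-x_*)/s\big),\qquad\zeta=g/\rho .
\]
Two integrations by parts give
\[
(A_s-A_{2s})_i=\int\nabla g\cdot\nabla u=\int\rho\,\nabla\zeta\cdot\nabla u+\int g\,\nabla\log\rho\cdot\nabla u .
\]
The last integral is $\mathcal O(Ms)$. We have $\|\nabla^j\zeta\|_1\le Cs^{1-j}$ and $\|\nabla^2\zeta\|_\infty\le Cs^{-1-d}$. By Taylor's formula and \eqref{eq:conf}, the integral $\int\rho\,\nabla\zeta\cdot\nabla u$ differs from $\int(\zeta(\nabla\varphi)-\zeta)\rho$ by at most $CM^2/s$. Using \eqref{H2b} and $\eps\le M\le s$, we obtain
\[
|A_s-A_{2s}|\le C\Big(Ms+\frac{M^2}s+\frac\eps{\log(e/\eps)}\Big).
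\]
Fix $L\ge2^N$. Sum this inequality over $s=LM,2LM,4LM,\dots$, until a scale $s_1\in(\delta/(2L),\delta/L]$ is reached. There are at most $C\log(e/\eps)$ terms, so
\[
|A_{LM}|\le|A_{s_1}|+C(M/L+\eps).
\]
By \eqref{H1} and \eqref{eq:limits}, $|A_{s_1}|\le C\eps(L/\delta)^N=o(M)$. Now \eqref{eq:small} gives $1\le C/L$ with $C$ independent of $L$, which is false for large $L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:llt}]
(a) We use Cram\'er's tilting. Assume that $\tau R\le c_0$, with $c_0$ small. Let $h=\nabla J(y_0)$, so that $\nabla K(h)=y_0$ and $|h|\le2R$. Let $\tilde\mu$ be the image of the probability measure $e^{h\cdot y-K(h)}\mu(dy)$ under $y\mapsto y-y_0$. For $|\xi|\le c_0/\tau$, its characteristic function is
\[
\exp\big(K(h+i\xi)-K(h)-i\xi\cdot\nabla K(h)\big)=\exp\big(-\tfrac12|\xi|^2+\mathcal O(\tau(R+|\xi|)|\xi|^2)\big),
\]
and the error term is at most $|\xi|^2/4$ in modulus. So Lemma \ref{lem:fourier} applies to $\tilde\mu$ at scale $\tau/c_0$, with $\kappa=C\tau R\le1$. Put $\tilde\zeta(z)=\zeta(y_0+z)e^{-h\cdot z}$. Then
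\[
\int\zeta\,d\mu=e^{-J(y_0)}\int\tilde\zeta\,d\tilde\mu,\qquad\|\nabla^j\tilde\zeta\|_1\le C\|\nabla^j\zeta\|_1 .
\]
By \eqref{eq:J}, $e^{-J(y_0)-h\cdot z}\omega(z)=q(y_0+z)(1+\mathcal O(\tau R))$ for $|z|\le1/R$. This proves (a) for $\tau R\le c_0$.

(b) Take a smooth partition of unity $(\vartheta_\alpha)$ subordinate to balls $B(y_\alpha,1/\jb{y_\alpha})$ of bounded overlap, with $|\nabla^j\vartheta_\alpha|\le C\jb{y_\alpha}^j$ for $j\le d+2$. Let $\zeta\ge0$ be smooth and supported in $\{\tau\jb y\le c_0/2\}$. Applying (a) to each $\vartheta_\alpha\zeta$ and summing, we get
\begin{equation}\label{eq:global}
\int\zeta q_--\mathcal E(\zeta)\le\int\zeta\,d\mu\le\int\zeta q_++\mathcal E(\zeta),
\end{equation}
where $q_\pm=(1\pm C\tau\jb y)q$ and $\mathcal E(\zeta)=C\sum_{j=1}^{d+2}\tau^j\int|\nabla^j\zeta|\,q$.

Let $\ell=L\tau$, with $L$ a large constant. Given $L$, choose $c_1$ so small that on $F^{5\ell}$ we have $\tau\jb y\le c_0/2$, $\ell\jb y\le1$ and $q_-\ge q/2$. In this region $q$ varies on balls of radius $\ell$ by a bounded factor, independent of $L$. Put
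\[
E=F^{3\ell}\setminus F^\ell,\qquad\zeta_1=\mathbf 1_{F^\ell}*\eta_\ell,\qquad\zeta_2=\mathbf 1_E*\eta_\ell,
\]
so that $\mathbf 1_F\le\zeta_1\le\zeta_1+\zeta_2\le\mathbf 1_{F^{4\ell}}$. The function $\zeta_1$ is supported in $F^{2\ell}$, where $\zeta_1+\zeta_2=1$. Hence, for $1\le j\le d+2$,
\[
|\nabla^j\zeta_1(y)|\le|\nabla^j\zeta_2(y)|\le C\ell^{-j-d}\,|E\cap B(y,\ell)| .
\]
For $L$ large enough it follows that
\[
\mathcal E(\zeta_1)+\mathcal E(\zeta_1+\zeta_2)\le\frac CL\int_Eq\le\int\zeta_2q_- .
\]
Applying \eqref{eq:global} to $\zeta_1$ and to $\zeta_1+\zeta_2$, we obtain
\[
\mu(F)\le\int(\zeta_1+\zeta_2)q_+\le\int_{F^{4\ell}}q_+,\qquad\mu(F^{4\ell})\ge\int\zeta_1q_-\ge\int_Fq_- .
\]
These inequalities imply (b).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ba} A. D. Barbour. Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields} 84 (1990).

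\bibitem{Be} R. J. Berman. Convergence rates for discretized Monge--Amp\`ere equations and quantitative stability of optimal transport. \emph{Found. Comput. Math.} 21 (2021).

\bibitem{Bo} T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{BJR} G. Bouchitt\'e, C. Jimenez and M. Rajesh. A new $L^\infty$ estimate in optimal mass transport. \emph{Proc. Amer. Math. Soc.} 135 (2007).

\bibitem{Br} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{CL} L. Caffarelli and Y. Y. Li. An extension to a theorem of J\"orgens, Calabi, and Pogorelov. \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem{CGHH} V. Chernozhukov, A. Galichon, M. Hallin and M. Henry. Monge--Kantorovich depth, quantiles, ranks and signs. \emph{Ann. Statist.} 45 (2017).

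\bibitem{CF} M. Colombo and M. Fathi. Bounds on optimal transport maps onto log-concave measures. \emph{J. Differential Equations} 271 (2021).

\bibitem{DM} A. Delalande and Q. M\'erigot. Quantitative stability of optimal transport maps under variations of the target measure. \emph{Duke Math. J.} 172 (2023).

\bibitem{Ei} U. Einmahl. Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case. \emph{J. Multivariate Anal.} 28 (1989).

\bibitem{EG} L. C. Evans and R. F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

\bibitem{FSWW} X. Fang, Z.-Y. Su, J. Wang and X. Wang. Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354 (2026).

\bibitem{FMN} V. F\'eray, P.-L. M\'eliot and A. Nikeghbali. \emph{Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}. Springer, 2016.

\bibitem{Fi} A. Figalli. \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society, 2017.

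\bibitem{GMS} T. O. Gallou\"et, G. Mijoule and Y. Swan. Regularity of solutions of the Stein equation and rates in the multivariate central limit theorem. arXiv preprint (May 2018).

\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto. Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{HBCM} M. Hallin, E. del Barrio, J. Cuesta-Albertos and C. Matr\'an. Distribution and quantile functions, ranks and signs in dimension $d$: a measure transportation approach. \emph{Ann. Statist.} 49 (2021).

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).

\bibitem{LA} S. Laha and M. Austern. A novel transport divergence with applications to strong coupling inequalities and efficient concentration inequalities. arXiv:2612.04286 (2026).

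\bibitem{MZ} D. M. Mason and H. H. Zhou. Quantile coupling inequalities and their applications. \emph{Probab. Surv.} 9 (2012).

\bibitem{Pe} V. V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.

\bibitem{Ra} M. Rai\v c. A multivariate central limit theorem for Lipschitz and smooth test functions. arXiv:1812.08268 (2018).

\bibitem{Ru} Y. Ruan. Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258 (2026).

\bibitem{Z96} A. Yu. Zaitsev. Estimates for the quantiles of smooth conditional distributions and the multidimensional invariance principle. \emph{Siberian Math. J.} 37 (1996).

\bibitem{Z02} A. Yu. Zaitsev. Estimates for the strong approximation in multidimensional central limit theorem. \emph{Proc. ICM Beijing 2002}, Vol. III. arXiv:math/0304373.

\end{thebibliography}

\end{document}
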